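\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\rd{\mathrm{d}}
\DeclareMathOperator{\OB}{OB}
\DeclareMathOperator{\CH}{CH}

\title{Algebraically overtwisted tight manifolds in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct algebraically overtwisted and tight contact manifolds in every odd dimension greater than $3$. In particular, the standard contact $5$-sphere contains a Legendrian sphere along which contact $1/k$ surgery is algebraically overtwisted and tight for every odd $k\ge 1$. Our examples also show that attaching a Weinstein handle can turn a tight manifold into an overtwisted one in every dimension at least $5$.
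\end{abstract}
\maketitle

\section{Introduction}
How much of the dichotomy between tight and overtwisted contact structures can holomorphic curves see? A manifold that is overtwisted in the sense of \cite{BEM} has vanishing contact homology \cite{BvK,CMP}, and a contact manifold with this vanishing property is called \emph{algebraically overtwisted} \cite{BN}. The converse fails in dimension $3$. Avdek \cite{Av23} proved that contact $1/k$ surgery along the right-handed trefoil with $tb=1$ is algebraically overtwisted and tight. Li and Zhou \cite{LZ} extended this to positive torus knots and conjectured it for all non-trivial rainbow closures of positive braids. Their conjecture follows from recent work of Avdek, Li and Zhou \cite[Corollary 1.3]{ALZ}, which covers every Legendrian knot with $tb=2g_s-1>0$.

In all of these results, tightness comes from Heegaard Floer homology \cite{LS}, a $3$-dimensional tool. Many algebraically overtwisted manifolds are known in higher dimensions \cite{Av21,Zh,ALZ}, but to our knowledge none of them has been shown to be tight. Whether tight ones exist was asked by Avdek \cite[Question 1.3]{Av23} and by Zhou \cite[Question 1.7]{Zh}. We show that they exist in every dimension. As in those papers, contact homology has coefficients in $\Q$ unless we say otherwise.

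\begin{theorem}\label{thm:main}
For every $n\ge 2$, there are infinitely many pairwise non-diffeomorphic closed connected contact $(2n+1)$-manifolds that are algebraically overtwisted and tight. They can be chosen to have either one of the following properties.
\begin{enumerate}
\item They are weakly fillable.
\item Their contact homology also vanishes with the fully twisted coefficients $\Q[H_2]$.
\end{enumerate}
In both cases, each of them becomes overtwisted after one Weinstein handle of index $3$ is attached. For $n=2$, the examples in (1) include $S^2\times S^3$, and those in (2) are integral homology spheres.
\end{theorem}

In dimension $5$, such manifolds arise from the standard sphere by the same surgeries as in \cite{Av23,LZ,ALZ}. We write $M_{1/k}(\Lambda)$ for the result of contact $1/k$ surgery along a Legendrian sphere $\Lambda\subset M$.

\begin{theorem}\label{thm:sphere}
The manifold $S^5_{1/k}(\Lambda)$, obtained from $(S^5,\xi_{std})$, is algebraically overtwisted and weakly fillable, hence tight,
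\begin{enumerate}
\item for every odd $k\ge 3$, when $\Lambda$ is the standard Legendrian unknot;
\item for every odd $k\ge 1$, when $\Lambda$ is a certain Legendrian sphere constructed in \S\ref{s:five}.
\end{enumerate}
\end{theorem}

Both theorems rest on the following criterion.

\begin{theorem}\label{thm:criterion}
Let $M$ be the boundary of a $6$-dimensional Weinstein domain $X$. Let $\Lambda\subset M$ be a Legendrian sphere such that $M_{+1}(\Lambda)$ is overtwisted, for example a loose one. Suppose that $X$ has a finite cover $\widetilde X$ such that every lift of $\Lambda$ is non-zero in $H_2(\widetilde X;\R)$. Then $M_{1/k}(\Lambda)$ is algebraically overtwisted and tight for every even $k\ge 2$. It is diffeomorphic to $M$, and it is weakly fillable if $[\Lambda]\neq 0$ in $H_2(X;\R)$.
\end{theorem}

Wand \cite{Wa} proved that Legendrian surgery preserves tightness in dimension $3$. Theorem \ref{thm:main} has the following immediate consequence.

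\begin{corollary}
Legendrian surgery does not preserve tightness in dimension $5$. Subcritical surgery does not preserve tightness in any odd dimension at least $7$.
\end{corollary}

The new part of these statements is tightness. For instance, the vanishing in Theorem \ref{thm:sphere}(1) follows from \cite{BvK,Av21}, and open books with left-handed twists of this kind were studied in \cite{CDvK}. Our tool is Seidel's observation \cite{Se} that the square of a Dehn twist on $T^*S^2$ becomes Hamiltonian isotopic to the identity after an arbitrarily small non-exact deformation of the symplectic form. Murphy and Siegel \cite{MS} used this fragility to construct Weinstein domains whose rigidity is detected only by twisted invariants. We use it to show that a weak filling survives an even number of $+1$ surgeries. To raise the dimension, we combine Bourgeois' construction \cite{Bo} with the branched covers of Niederkr\"uger and Presas \cite{NP}.

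The method gives nothing new in dimension $3$. It also needs a $2$-sphere of non-zero symplectic area, so it leaves the following open.

\begin{question}
Does $S^{2n+1}$, $n\ge 2$, carry an algebraically overtwisted tight contact structure? In particular, is contact $1/k$ surgery along the standard unknot in $S^5$ tight for even $k\ge 4$?
\end{question}

\section{Surgeries, contact homology and weak fillings}
This section collects the known results that we use. Contact structures are cooriented, and a cobordism from $Y$ to $Y'$ has concave boundary $Y$ and convex boundary $Y'$. We write $\lambda_{st}=\frac12r^2\rd\theta$ on $\C$, and $\D(R)\subset\C$ for the disk of radius $R$.

\subsection{Contact $1/k$ surgery}\label{ss:surgery}
Let
\[
T^*S^2=\{(q,p)\in\R^3\times\R^3 : |q|=1,\ q\cdot p=0\},\qquad \lambda=p\cdot\rd q.
\]
For $\delta>0$, choose a non-increasing smooth function $\rho:[0,\infty)\to[0,\pi]$ with $\rho=\pi$ on $[0,\delta/2]$ and $\rho=0$ on $[\delta,\infty)$. The Dehn twist $\tau$ rotates $(q,p)$ about the axis $q\times p$ through the angle $\rho(|p|)$, and it is the antipodal map on the zero section. For $j\in\Z$ we have $(\tau^j)^*\lambda-\lambda=\rd f$, where $f=-j\int_{|p|}^\infty r\rho'(r)\,\rd r$. The function $f$ is supported in $\{|p|\le\delta\}$ and satisfies $|f|\le\pi|j|\delta$.

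Let $\Lambda$ be a Legendrian sphere in a contact $5$-manifold $M$. For a suitable contact form $\alpha$, it has a neighborhood
\[
N=V\times(-\epsilon,\epsilon)_z,\qquad V=\{|p|<\epsilon\},\qquad \alpha|_N=\rd z+\lambda.
\]
Given a compactly supported diffeomorphism $\phi$ of $V$, define $M_\phi$ by replacing $N$ with the two pieces
\[
N^-=V\times(-\epsilon,\epsilon/4),\qquad N^+=V\times(-\epsilon/4,\epsilon),
\]
where $(v,z)\in N^-$ is glued to $(\phi(v),z)\in N^+$ for $|z|<\epsilon/4$. Fix a non-decreasing smooth function $b(z)$ with $b=0$ for $z\le-3\epsilon/4$ and $b=1$ for $z\ge-\epsilon/2$. Take $\phi=\tau^j$, with $\delta<\epsilon$ so small that
\begin{equation}\label{eqn:small}
\pi|j|\delta\max b'<1/2.
\end{equation}
Let $\alpha_\phi$ equal $\rd z+\lambda+\rd(bf)$ on $N^-$ and $\alpha$ elsewhere. This is a contact form on $M_\phi$, and $\rd\alpha_\phi=\rd\lambda$ on both $N^\pm$.

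Following Avdek \cite{Av21}, contact $1/k$ surgery is the case $j=\pm k$. The sign is fixed by (S1) below and plays no other role. We put $M_{1/0}(\Lambda)=M$, and we let $\Lambda'=\Lambda\times\{\epsilon/2\}$ be the push-off of $\Lambda$, which persists after surgery. We write $\OB(\tau^m)$ for the contact open book with page $D^*S^2$ and monodromy $\tau^m$. The following facts are from \cite{Av21}; see also \cite{vK}.
\begin{enumerate}
\item[(S1)] $M_{-1}(\Lambda)$ is the result of attaching a Weinstein $3$-handle along $\Lambda$.
\item[(S2)] Contact $1/l$ surgery on $M_{1/k}(\Lambda)$ along $\Lambda'$ gives $M_{1/(k+l)}(\Lambda)$. In particular, attaching one Weinstein $3$-handle to $M_{1/k}(\Lambda)$ gives $M_{1/(k-1)}(\Lambda)$.
\item[(S3)] Contact $1/k$ surgery on $\OB(\tau^m)$ along the zero section of a page gives $\OB(\tau^{m-k})$.
\item[(S4)] The Liouville connected sum along a page is a Weinstein cobordism from $\OB(\tau^l)\sqcup\OB(\tau^m)$ to $\OB(\tau^{l+m})$, with one $(i+1)$-handle for each $i$-handle of the page. Thus it consists of a $1$-handle joining the two components, followed by a $3$-handle.
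\end{enumerate}

\subsection{Vanishing of contact homology}
\begin{theorem}[{\cite[Theorem 1.1 and \S3]{CMP}}]\label{thm:CMP}
In dimension at least $5$, the following contact manifolds are overtwisted:
\begin{enumerate}
\item the result of contact $+1$ surgery along a loose Legendrian sphere;
\item negatively stabilized open books, in particular $\OB(\tau^{-1})$;
\item $(Y\times\D(R),\ker(\alpha+\lambda_{st}))$, when $(Y,\ker\alpha)$ is overtwisted and $R$ is sufficiently large.
\end{enumerate}
Moreover, every overtwisted manifold contains a plastikstufe that lies in a smooth ball.
\end{theorem}

\begin{proposition}\label{prop:vanish}
Let $W$ be an exact cobordism from $Y$ to an overtwisted manifold $Y'$. Then $\CH(Y)=0$. If $H_2(Y;\Z)\to H_2(W;\Z)$ is an isomorphism, then also $\CH(Y;\Q[H_2(Y)])=0$.
\end{proposition}
\begin{proof}
By \cite[Theorem 1.3]{BvK} and \cite{CMP}, the contact homology of $Y'$ vanishes over $\Q[H_2(Y')]$ and over $\Q$. The cobordism induces a unital algebra map $\CH(Y')\to\CH(Y)$ \cite{Pa}, so $1=0$ in $\CH(Y)$. Recording the homology classes of the curves lifts this to a unital map $\CH(Y';\Q[H_2(Y')])\to\CH(Y;\Q[H_2(W)])$; see \cite[\S1]{Pa} and \cite[\S2]{LW}. This gives the second claim.
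\end{proof}
The twisted statement will be needed only for Theorem \ref{thm:main}(2) with $n\ge3$.

\subsection{Weak fillings}
We follow Massot, Niederkr\"uger and Wendl \cite{MNW}. A $2$-form $\eta$ on a closed contact manifold $(Y^{2n+1},\ker\alpha)$ \emph{dominates} the contact structure if
\begin{equation}\label{eqn:dominate}
\alpha\wedge\big((1-c)\eta+c\,\rd\alpha\big)^n>0\qquad\text{for all }c\in[0,1].
\end{equation}
This condition is independent of $\alpha$, is $C^0$-open in $\eta$, and holds for $\eta=\rd\alpha$. A compact symplectic manifold $(X,\omega)$ with oriented boundary $Y$ is a \emph{weak filling} if $\omega|_Y$ dominates.

\begin{lemma}[\cite{MNW}]\label{lem:collar}
Let $(X,\omega)$ be a weak filling of $(Y,\ker\alpha)$, and let $\Omega$ be a closed $2$-form on $Y$ cohomologous to $\omega|_Y$. Then $\omega$ extends to a symplectic form on $\widehat X=X\cup([0,\infty)_t\times Y)$ that equals $\Omega+\rd(t\alpha)$ for large $t$.
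\end{lemma}
\begin{proof}
In a suitable collar, $\omega=\omega|_Y+\rd(t\alpha)$. By \eqref{eqn:dominate}, this formula is symplectic for all $t\ge0$. Add $\rd(\chi(t)\gamma)$, where $\rd\gamma=\Omega-\omega|_Y$ and $\chi$ increases slowly from $0$ to $1$ in a region where $t$ is large.
\end{proof}

\begin{proposition}\label{prop:tight}
Suppose that a finite cover of $Y$ has a weak filling $X$, and that either $\dim X=6$ or $c_1(X)$ vanishes on $\pi_2(X)$. Then $Y$ is tight.
\end{proposition}
\begin{proof}
Either hypothesis makes $X$ semipositive. A closed contact manifold containing a plastikstufe inside a ball has no semipositive weak filling \cite{MNW}. So the cover is tight by Theorem \ref{thm:CMP}. An overtwisted disk in $Y$ would lift to the cover.
\end{proof}

\section{Fragile Dehn twists}
Let $\sigma$ be the standard area form of $S^2$, pulled back to $T^*S^2$. The form $\omega_a=\rd\lambda+a\sigma$ is symplectic for every $a\in\R$. Our sign convention is $\iota_{X_H}\omega_a=-\rd H$. The next lemma is due to Seidel \cite{Se}. We give the proof because we need the bound on the Hamiltonian.

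\begin{lemma}\label{lem:fragile}
Let $j$ be even. There is a smooth family $(\phi_a)_{a\in\R}$ of diffeomorphisms of $T^*S^2$, supported in $\{|p|\le\delta\}$, such that $\phi_0=\tau^j$ and $\phi_a^*\omega_a=\omega_a$. For $a\ne0$, the map $\phi_a$ is the time-one flow, with respect to $\omega_a$, of an autonomous Hamiltonian $H_a$ that is supported in $\{|p|\le\delta\}$ and satisfies $|H_a|\le\pi|j|\delta$.
\end{lemma}
\begin{proof}
For $w\in\R^3$, let $w^\#=(w\times q,w\times p)$ be the infinitesimal rotation about $w$. We have $\iota_{w^\#}\rd\lambda=-\rd(w\cdot(q\times p))$ and $\iota_{w^\#}\sigma=\rd(w\cdot q)$. So the $SO(3)$-action on $(T^*S^2,\omega_a)$ has the equivariant moment map
\[
\mu_a=q\times p-aq,\qquad |\mu_a|^2=|p|^2+a^2.
\]
Define $\phi_a(x)$ by rotating $x$ about the axis $\mu_a(x)$ through the angle $j\rho(|\mu_a(x)|)$. Where $0<|\mu_a(x)|<\delta/2$, this angle is $j\pi\in2\pi\Z$, so $\phi_a(x)=x$. We also put $\phi_a(x)=x$ where $\mu_a(x)=0$. Then $\phi_a(x)$ is smooth in $(a,x)$, and $\phi_0=\tau^j$.

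For $a\neq0$, the function $\mu_a$ has no zeros, so
\[
H_a=-j\int_{|\mu_a|}^\infty\rho(r)\,\rd r
\]
is smooth. It has the stated support and bound. Its Hamiltonian vector field at $x$ is $j\rho(|\mu_a(x)|)\,w^\#(x)$, where $w=\mu_a(x)/|\mu_a(x)|$. By equivariance, rotating $x$ about $w$ does not change $\mu_a(x)$. Hence the time-one flow is $\phi_a$.
\end{proof}

In particular, $\tau^j$ is smoothly isotopic to the identity with compact support, so surgery with even $k$ does not change the diffeomorphism type.

\begin{proposition}\label{prop:filling}
Let $(X,\omega)$ be a weak filling of a closed contact $5$-manifold $M$. Let $\Lambda_1,\ldots,\Lambda_m\subset M$ be disjoint Legendrian spheres with $\int_{\Lambda_i}\omega\ne0$ for all $i$, and let $k$ be even. Then the result of contact $1/k$ surgery along all the $\Lambda_i$ has a weak filling $(X',\omega')$. There is a diffeomorphism $X'\cong X$ preserving $c_1$, and $\int_{\Lambda_i'}\omega'\neq0$ for all $i$.
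\end{proposition}
\begin{proof}
The idea is to realize the surgered manifold as a hypersurface in $\widehat X$ on which the characteristic flow picks up the holonomy $\phi_a$.

\emph{Step 1: coordinates.} Choose $\alpha$ and $\epsilon$ so that $\alpha=\rd z+\lambda$ on disjoint neighborhoods $\{|p|<3\epsilon,\ |z|<3\epsilon\}$ of the $\Lambda_i$. Each of these retracts onto $\Lambda_i$. So we can choose a closed form $\Omega$ on $M$, cohomologous to $\omega|_M$, that equals $c_i\sigma$ on the smaller neighborhood $\{|p|<2\epsilon,\ |z|<2\epsilon\}$ of $\Lambda_i$. Here $c_i\neq 0$ by hypothesis. Let $j=\pm k$ as in \S\ref{ss:surgery}, and fix $\delta<\epsilon$ satisfying \eqref{eqn:small}.

Extend $\omega$ to $\widehat X$ by Lemma \ref{lem:collar}. For small $s>0$, put $u=st$. Then
\[
s\omega=\rd(u\alpha)+s\Omega\qquad\text{on }\{u\ge 1/2\}.
\]
We identify $M$ with $\{u=1\}$, on which $s\omega$ restricts to $\eta_s=\rd\alpha+s\Omega$. Near $\Lambda_i$, use $v=(q,up)$, $z$ and $u$ as coordinates. In them, $u\alpha=u\,\rd z+\lambda$ and $\sigma$ is unchanged. We obtain a chart
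\[
Q_i=V\times(-\epsilon,\epsilon)_z\times(1/2,2)_u,\qquad s\omega|_{Q_i}=\omega_{sc_i}+\rd u\wedge\rd z.
\]

\emph{Step 2: the hypersurface.} Let $\Gamma_s\subset\widehat X$ agree with $\{u=1\}$ outside the $Q_i$, and with the graph
\[
u=1-b'(z)H_{sc_i}(v)
\]
inside $Q_i$. By \eqref{eqn:small} and Lemma \ref{lem:fragile}, the graph stays in $Q_i$, and it equals $\{u=1\}$ outside a compact subset. So $\Gamma_s$ is a smooth closed hypersurface. It bounds a compact domain $X_s\subset\widehat X$ diffeomorphic to $X$.

For any $s\in\R$, let $M_s$ be obtained from $M$ by regluing the neighborhood $N_i$ of each $\Lambda_i$ with $\phi_{sc_i}$, as in \S\ref{ss:surgery}. On $N_i$ we have $\eta_s=\omega_{sc_i}$, and $\phi_{sc_i}$ preserves this form. So $\eta_s$ induces a $2$-form on $M_s$, which we again call $\eta_s$. We claim that
\begin{equation}\label{eqn:iso}
(M_s,\eta_s)\cong(\Gamma_s,s\omega|_{\Gamma_s})\qquad\text{for small }s>0.
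\end{equation}
Fix $i$, write $a=sc_i$ and $H=H_a$, and let $\psi_t$ be the flow of $X_H$. Use $(v,z)$ as coordinates on the graph. Define $\Psi:M_s\to\Gamma_s$ to be the identity outside the pieces $N_i^\pm$, and
\[
\Psi(v,z)=(\psi_{b(z)}(v),z)\ \text{ on }N_i^-,\qquad \Psi(v,z)=(v,z)\ \text{ on }N_i^+.
\]
Since $\psi_1=\phi_a$, this is a well-defined diffeomorphism. On the graph, $s\omega$ restricts to $\omega_a-b'\,\rd H\wedge\rd z$, which is $\omega_a$ on the image of $N_i^+$. On $N_i^-$ we have $\Psi_*\partial_z=b'X_H+\partial_z$, and
\[
\iota_{b'X_H+\partial_z}\big(\omega_a-b'\,\rd H\wedge\rd z\big)=-b'\,\rd H+b'\,\rd H=0.
\]
Thus $\partial_z$ lies in the kernel of $\Psi^*(s\omega)$. On each slice $V\times\{z\}$, this pull-back equals $\psi_{b(z)}^*\omega_a=\omega_a$. Hence $\Psi^*(s\omega)=\eta_s$, which proves \eqref{eqn:iso}.

\emph{Step 3: domination.} The maps $\phi_a$ depend smoothly on $a$, also at $a=0$. So the closed manifolds $M_s$ form a smooth fiber bundle over $\R$, on which $\eta_s$ is a smooth family of fiberwise $2$-forms. Trivializing the bundle, we regard the $\eta_s$ as forms on $M_0$ that converge uniformly to $\eta_0$ as $s\to0$.

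Now $M_0$ is the result of contact $1/k$ surgery, and $\eta_0$ is the differential of its contact form. Since \eqref{eqn:dominate} is an open condition, $\eta_s$ dominates the contact structure of $M_0$ for small $s>0$. The orientations agree, because $\Psi$ is the identity away from the surgery regions. By \eqref{eqn:iso}, $(X',\omega')=(X_s,s\omega)$ is a weak filling of $M_0$.

Finally, $X_s$ and $X$ are both deformation retracts of $\widehat X$, so they have the same $c_1$. The push-off $\Lambda_i'$ has area $4\pi sc_i\neq0$.
\end{proof}

\section{Examples in dimension five}\label{s:five}
\begin{proof}[Proof of Theorem \ref{thm:criterion}]
By (S2), there is a Weinstein cobordism from $M_{1/k}(\Lambda)$ to the overtwisted manifold $M_{+1}(\Lambda)$. So $M_{1/k}(\Lambda)$ is algebraically overtwisted by Proposition \ref{prop:vanish}. It is diffeomorphic to $M$ by Lemma \ref{lem:fragile}.

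The neighborhood $N$ of $\Lambda$ is simply connected. Hence contact $1/k$ surgery on $\partial\widetilde X$ along all lifts of $\Lambda$ gives a finite cover of $M_{1/k}(\Lambda)$. There are finitely many lifts, each non-zero in real homology. So some closed $2$-form on $\widetilde X$ has non-zero integral over all of them. Adding a small multiple of this form to the exact symplectic form gives a weak filling of $\partial\widetilde X$ to which Proposition \ref{prop:filling} applies. Thus the cover is weakly fillable, and $M_{1/k}(\Lambda)$ is tight by Proposition \ref{prop:tight}. If $[\Lambda]\ne0$ in $H_2(X;\R)$, we may take $\widetilde X=X$.
\end{proof}

This is consistent with the non-fillability of $M_{+1}(\Lambda)$. The handle leading from $M_{1/2}(\Lambda)$ to $M_{+1}(\Lambda)$ is attached along a sphere whose lifts have non-zero area, so the symplectic form does not extend over it.

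Let $X_0=D^*S^2\times\D(1)$, with corners rounded. Its boundary is $\OB(\mathrm{id})$, which is diffeomorphic to $S^2\times S^3$. The zero section $\Lambda_0$ of a page generates $H_2(X_0;\R)$. By (S3), $+1$ surgery along $\Lambda_0$ gives $\OB(\tau^{-1})$, which is overtwisted. So Theorem \ref{thm:criterion} applies to $(X_0,\Lambda_0)$ with the trivial cover. It also applies to $(X_0\natural A,\Lambda_0)$ for any connected $6$-dimensional Weinstein domain $A$, because a connected sum with an overtwisted manifold is overtwisted.

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
(1) We have $(S^5,\xi_{std})=\OB(\tau)$, and the standard unknot is the zero section of a page. By (S3), contact $1/k$ surgery along it gives $\OB(\tau^{1-k})=(\partial X_0)_{1/(k-1)}(\Lambda_0)$. As $k-1\ge2$ is even, the claim follows from Theorem \ref{thm:criterion}.

(2) By (S1) and (S3), $\OB(\tau^3)$ bounds a Weinstein domain $A$, obtained from $X_0$ by attaching three handles. Consider
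\[
Y=\OB(\tau^{-2})\,\#\,\OB(\tau^3)=\big(\partial(X_0\natural A)\big)_{1/2}(\Lambda_0).
\]
By Theorem \ref{thm:criterion} and its proof, $Y$ is algebraically overtwisted and has a weak filling $(X',\omega')$. The form $\omega'|_Y$ is not exact, by the last assertion of Proposition \ref{prop:filling}.

By (S4), there is a Legendrian sphere $S\subset Y$ with $Y_{-1}(S)=\OB(\tau)=(S^5,\xi_{std})$. Let $\Lambda\subset S^5$ be the push-off of $S$. By (S2),
\[
S^5_{1/k}(\Lambda)=Y_{1/(k-1)}(S).
\]
For $k\ge1$, this manifold has a Weinstein cobordism to $Y$, so it is algebraically overtwisted.

Let $W$ be the cobordism from $Y$ to $S^5$ given by the $3$-handle along $S$. Then $H_2(W)=H_2(Y)/\langle[S]\rangle$. Read upside down, $W$ is a $3$-handle attached to $S^5$, so $H_2(W)=0$. Therefore $[S]$ generates $H_2(Y)$, and $\int_S\omega'\ne0$. For odd $k$, Proposition \ref{prop:filling} now shows that $Y_{1/(k-1)}(S)$ is weakly fillable. It is tight by Proposition \ref{prop:tight}.
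\end{proof}

\begin{proposition}\label{prop:base}
Theorem \ref{thm:main} holds for $n=2$. Moreover, each example has a finite cover, trivial in case (1), that admits a weak filling with $c_1=0$.
\end{proposition}
\begin{proof}
For (1), apply Theorem \ref{thm:criterion} with $k=2$ to $\Lambda_0$ in the boundary connected sum of $m$ copies of $X_0$. This domain has $c_1=0$, and its boundary is $\#^m(S^2\times S^3)$.

For (2), let $P$ be the Poincar\'e homology sphere, and let $P_0$ be the complement of an open ball in $P$. A Morse function on $P$ with a single local maximum gives a Weinstein handle decomposition of $D^*P$ with a single $3$-handle \cite{CE}. Let $X$ be the union of the handles of index at most $2$. Stabilizing the attaching sphere of the $3$-handle gives a loose Legendrian sphere $\Lambda\subset\partial X$ in the same homotopy class \cite{Mu}. There is a homotopy equivalence $X\simeq P_0$ under which $\Lambda$ is homotopic to $\partial P_0$.

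Since $X$ is acyclic, $c_1(X)=0$ and $\partial X$ is an integral homology sphere. The universal cover of $P_0$ is $S^3$ with $120$ balls removed, and each of its boundary spheres is non-zero in real homology. So Theorem \ref{thm:criterion} applies, and $(\partial X)_{1/2}(\Lambda)$ is an algebraically overtwisted tight homology sphere. As $H_2=0$, twisted and untwisted contact homology coincide.

The same argument works in the boundary connected sum of $m$ copies of $X$, using the cover pulled back from the summand that contains $\Lambda$. The resulting homology spheres have fundamental group the free product of $m$ copies of $\pi_1(P)$, so they are pairwise distinct.

In both cases, one $3$-handle turns $M_{1/2}(\Lambda)$ into the overtwisted manifold $M_{+1}(\Lambda)$ by (S2). The weak fillings have $c_1=0$ by Proposition \ref{prop:filling}.
\end{proof}

\section{Higher dimensions}
Throughout this section, $(Y^{2n+1},\xi=\ker\alpha)$ is closed and connected, with $n\ge2$. For a closed connected surface $\Sigma$, we call a contact form $\beta$ on $Y\times\Sigma$ \emph{fibered} if it restricts to $\alpha$ on every fiber $Y\times\{x\}$. We orient $\Sigma$ so that the contact orientation is the product orientation.

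The next two lemmas are variants of known results. Compare \cite{NP} for the first, and \cite{MNW,Gi,LMN} for the second. We prove them in the form that we need.

\begin{lemma}\label{lem:large}
For every $R>0$, there is a closed surface $\Sigma$ of arbitrarily large genus, an embedded disk $\D(R)\subset\Sigma$, and a fibered contact form $\beta$ on $Y\times\Sigma$ that equals $\alpha+\lambda_{st}$ on $Y\times\D(R)$.
\end{lemma}
\begin{proof}
By Bourgeois \cite{Bo}, $Y\times T^2$ has a contact form
\[
\beta_0=\alpha_0+\Phi_1\,\rd x_1+\Phi_2\,\rd x_2,
\]
where $\alpha_0$ is a contact form for $\xi$ and $\Phi_1,\Phi_2\in C^\infty(Y)$. We may assume that $(x_1,x_2)$ is positively oriented. We first put $\beta_0$ in standard form near a point of $T^2$, which we take as the origin. Let $(r,\theta)$ be polar coordinates there.

For $x\in\R^2$, let $E_x$ be the contact vector field on $Y$ with $\alpha_0(E_x)=-x_1\Phi_1-x_2\Phi_2$, and let $\psi_x$ be its time-one flow. Since $E_x$ is linear in $x$, the map $\psi_{tx}$ is the time-$t$ flow of $E_x$. Let $\chi$ be a cut-off function that equals $1$ near the origin, and put
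\[
\Psi(y,x)=(\psi_{\chi(x)x}(y),x).
\]
This is a diffeomorphism of $Y\times T^2$ that preserves $\xi$ on each fiber. So a positive multiple $\beta_1$ of $\Psi^*\beta_0$ is fibered. Near the origin, $\Psi_*(r\partial_r)=E_x+r\partial_r$ lies in $\ker\beta_0$. Therefore, for small $r>0$,
\[
\beta_1=\alpha+G\,\rd\theta,
\]
where $G=\beta_1(\partial_\theta)$ tends to $0$ as $r\to0$.

For any function $G(y,r,\theta)$, we have
\[
(\alpha+G\,\rd\theta)\wedge\big(\rd(\alpha+G\,\rd\theta)\big)^{n+1}=(n+1)\,\partial_rG\ \alpha\wedge(\rd\alpha)^n\wedge\rd r\wedge\rd\theta.
\]
So the contact condition is $\partial_rG>0$, and our $G$ is positive for small $r>0$. Fix a small $r_0>0$, and choose $c>0$ with $cr^2/2\le G$ for $r_0\le r\le2r_0$. Let $\kappa(r)$ be non-decreasing, equal to $0$ for $r\le r_0$ and to $1$ for $r\ge2r_0$. Then $\kappa G+(1-\kappa)cr^2/2$ still has positive $r$-derivative, and we replace $G$ by this function. After rescaling $r$, the new fibered contact form equals $\alpha+\lambda_{st}$ on some $Y\times\D(r_1)$.

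Do this at two points of $T^2$, with the same $r_1$. Let $\Sigma\to T^2$ be a cyclic cover of degree $d$ that is totally ramified over these two points and unramified elsewhere. It has genus $d$. Pull back the contact form over the complement of the two ramification points. Near each of them, give $\Sigma$ the polar coordinates $(r',\theta')$ in which the covering map is
\[
r=r'/\sqrt d,\qquad\theta=d\cdot\theta'.
\]
Then $\frac12r^2\rd\theta$ pulls back to $\frac12r'^2\rd\theta'$. So the form extends to a fibered contact form on $Y\times\Sigma$ that equals $\alpha+\lambda_{st}$ on $Y\times\D(\sqrt d\,r_1)$. It remains to take $d$ large.
\end{proof}

\begin{lemma}\label{lem:product}
Let $(X,\omega)$ be a weak filling of $Y$, let $\beta$ be a fibered contact form on $Y\times\Sigma$, and let $\nu$ be a positive area form on $\Sigma$. Then $(X\times\Sigma,\omega+K\nu)$ is a weak filling of $(Y\times\Sigma,\ker\beta)$ for large $K$.
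\end{lemma}
\begin{proof}
Write $\ker\beta=\xi\oplus E$, where $E$ is the $\rd\beta$-orthogonal complement of $\xi$. The bundle $E$ projects isomorphically to $T\Sigma$, and $\rd\beta|_E=h\nu$ with $h>0$. We must show that
\[
B_c=(\omega+K\nu+c\,\rd\beta)|_{\ker\beta}
\]
has positive top power for all $c\ge0$.

The restriction $B_c|_\xi=(\omega+c\,\rd\alpha)|_\xi$ does not depend on $K$ and has positive top power. By \eqref{eqn:dominate} and compactness, its inverse is bounded uniformly in $c\ge0$. Fix a metric on $\Sigma$ with area form $\nu$, and let $e_1,e_2\in E$ lift a positive orthonormal frame. Then $B_c(e_i,\cdot)|_\xi=\omega(e_i,\cdot)|_\xi$ is independent of $c$ and $K$. Hence the vectors $v_i\in\xi$ defined by $B_c(v_i,\cdot)|_\xi=B_c(e_i,\cdot)|_\xi$ are bounded uniformly in $c$ and $K$.

The vectors $e_i-v_i$ span the $B_c$-orthogonal complement of $\xi$, and
\[
B_c(e_1-v_1,e_2-v_2)=K+ch+\omega(e_1,e_2)-\omega(v_1,e_2).
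\]
The last two terms are uniformly bounded. So for large $K$, this is positive for all $c\ge0$.
\end{proof}

\begin{lemma}\label{lem:handle}
Let $(W,\lambda_W)$ be the cobordism from $Y$ to $Y'$ given by one Weinstein $3$-handle attached along $S\subset Y$, and let $\alpha=\lambda_W|_Y$. Assume that $Y'$ is overtwisted. Then there is $R>0$ with the following property. If a closed contact manifold $(Z,\ker\beta)$ of dimension $2n+3$ contains $Y\times\D(R)$ with $\beta=\alpha+\lambda_{st}$, then attaching a Weinstein $3$-handle to $Z$ along $S\times\{0\}$ gives an overtwisted manifold.
\end{lemma}
\begin{proof}
Let $\alpha'=\lambda_W|_{Y'}$. By Theorem \ref{thm:CMP}(3), there is $R_0$ such that $(Y'\times\D(R_0),\ker(\alpha'+\lambda_{st}))$ is overtwisted. We take $R=R_0+2$.

Let $L$ be the Liouville vector field of $W$, and let $w_0$ be its unique zero. Let $F:W\to[0,1]$ be a Lyapunov function with $F^{-1}(0)=Y$ and $F^{-1}(1)=Y'$, so that $\rd F(L)>0$ away from $w_0$. Choose a smooth function $g(r)$ with $g=1$ for $r\le R_0$, with $g=0$ for $r\ge R_0+1$, and with $g'<0$ in between. Consider
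\[
C=\{(w,\zeta)\in W\times\D(R_0+1) : F(w)\le g(|\zeta|)\},
\]
with the Liouville form $\lambda_W+\lambda_{st}$ and its vector field $L'=L+\frac12r\partial_r$.

Attach a negative cylindrical end to $W$. The field $L'$ is then transverse to $Y\times\D(R)$, on which the Liouville form restricts to $\alpha+\lambda_{st}=\beta$. Its flow identifies a neighborhood of this hypersurface with a neighborhood of $\{0\}\times Y\times\D(R)$ in the symplectization of $Z$, preserving Liouville forms. Use this identification to glue $C$ to $[-1,0]\times Z$, and call the result $W'$.

The upper boundary $Z'$ of $W'$ is obtained from $\{0\}\times Z$ by replacing $Y\times\D(R_0+1)$ with the hypersurface $\{F(w)=g(|\zeta|)\}$. It is smooth, since this hypersurface coincides with $Y\times\C$ for $r\ge R_0+1$. Along it,
\[
L'(F-g)=\rd F(L)-\tfrac12rg'(r)>0.
\]
Indeed, where $g'=0$ we have $w\in Y\cup Y'$, and so $\rd F(L)>0$. Thus $W'$ is a Liouville cobordism from $Z$ to $Z'$. The manifold $Z'$ contains $Y'\times\D(R_0)$ with the form $\alpha'+\lambda_{st}$, so it is overtwisted.

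It remains to identify $Z'$. The Liouville field of $W'$ has the single zero $(w_0,0)$. Near this zero, $W'$ is the product of a standard $3$-handle with $(\C,\lambda_{st})$, which is a standard $3$-handle of dimension $2n+4$. The stable disk of the zero meets $Z$ in $S\times\{0\}$. In each time direction, every trajectory either converges to the zero or leaves through the boundary. Hence the Liouville flow identifies $Z'$ with the convex boundary of a thin standard handle attached to $Z$ along $S\times\{0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove by induction on $n\ge2$ that there are infinitely many pairwise non-diffeomorphic closed connected contact $(2n+1)$-manifolds $Y$ with the following properties.
\begin{enumerate}
\item[(a)] A finite cover $\widetilde Y$ of $Y$ has a weak filling $X$ such that $c_1(X)$ vanishes on $\pi_2(X)$. In case (1), $\widetilde Y=Y$.
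\item[(b)] Attaching a Weinstein $3$-handle along some isotropic sphere $S\subset Y$ gives an overtwisted manifold. In case (2), $[S]=0$ in $H_2(Y;\Z)$.
\end{enumerate}
For $n=2$, this is Proposition \ref{prop:base}. Given such a $Y$, take $\alpha$ and $R$ from Lemma \ref{lem:handle}. Then take $\Sigma$, of positive genus, and $\beta$ from Lemma \ref{lem:large}. Put $Z=(Y\times\Sigma,\ker\beta)$.

By Lemma \ref{lem:handle}, $Z$ satisfies (b) with the sphere $S\times\{0\}$. The pull-back of $\beta$ to $\widetilde Y\times\Sigma$ is fibered, so Lemma \ref{lem:product} shows that $X\times\Sigma$ weakly fills this cover of $Z$. Since $\pi_2(\Sigma)=0$, the class $c_1(X\times\Sigma)$ vanishes on $\pi_2(X\times\Sigma)$. So $Z$ satisfies (a). Letting the genus of $\Sigma$ grow gives infinitely many diffeomorphism types, which completes the induction.

By (a) and Proposition \ref{prop:tight}, each $Y$ is tight, and in case (1) it is weakly fillable. By (b) and Proposition \ref{prop:vanish}, it is algebraically overtwisted. In case (2), the handle cobordism $W$ is homotopy equivalent to $Y$ with a $3$-cell attached along a null-homologous sphere. Hence $H_2(Y;\Z)\to H_2(W;\Z)$ is an isomorphism, and Proposition \ref{prop:vanish} gives $\CH(Y;\Q[H_2(Y)])=0$.
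\end{proof}

\end{document}
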